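\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fill}{\operatorname{fill}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Local models for entire functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A local model is a holomorphic map $g$ with an irrationally indifferent fixed point, together with a full invariant continuum $K$ that contains the fixed point and near which $g$ is one-to-one. We show that every local model occurs: $g$ is quasiconformally conjugate on $K$ to a transcendental entire function. It follows that every irrational number is the rotation number of a Siegel disk of a transcendental entire function, that a bounded Siegel disk of an entire function can have a pseudo-circle as its boundary, and that an entire function can have a Cremer point without small cycles.
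\end{abstract}

\maketitle

\section{Introduction}

A fixed point $0$ of a holomorphic map $g$ is irrationally indifferent if $g'(0)=e^{2\pi i\theta}$ for an irrational $\theta$, called the rotation number. If $g$ is conformally conjugate to a rotation near $0$, the largest domain on which this holds is called a Siegel disk. Otherwise $0$ is called a Cremer point.

One way to get an entire function with some dynamical property is to build a partially defined map with that property, a model, and then apply a theorem that turns models into entire functions. Bishop \cite{Bi1}, extending work of Rempe-Gillen \cite{Re}, proved such a theorem for the dynamics near infinity. He showed that every model of disjoint type is quasiconformally conjugate, near its Julia set, to an entire function with bounded singular set (see also \cite{Bi2}). Those models are expanding. At the opposite extreme are maps near an indifferent fixed point. Here the known local examples, such as those of P\'erez-Marco \cite{PM1} and Ch\'eritat \cite{Ch}, behave in ways that have never been seen in a polynomial. The purpose of this paper is to show that all of them occur for entire functions.

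A compact set is full if its complement is connected. We call $(g,K)$ a \emph{local model} if
\begin{enumerate}
\item $K\subset\C$ is a full continuum containing $0$,
\item $g$ is holomorphic and one-to-one on a neighborhood of $K$, and $g(K)=K$,
\item $0$ is an irrationally indifferent fixed point of $g$.
\end{enumerate}
For example, $K$ might be a closed disk on which $g$ is a rotation, the closure of a Siegel disk with its holes filled in, or a hedgehog around a Cremer point.

\begin{thm}[All local models occur]\label{main}
Let $(g,K)$ be a local model and $\epsilon>0$. There are a transcendental entire function $f$ and a quasiconformal map $\varphi:\C\to\C$ fixing $0$ so that
$$ f\circ\varphi=\varphi\circ g \quad\text{on } K.$$
Moreover,
\begin{enumerate}
\item the quasiconstant of $\varphi$ is at most $1+\epsilon$, and $\varphi_{\bar z}=0$ almost everywhere on $K$, so $\varphi$ is conformal on the interior of $K$,
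\item $f'(0)=g'(0)$,
\item if $0$ has a neighborhood so that every forward $g$-orbit staying in it is contained in $K$, then the same is true for $f$ and $\varphi(K)$.
\end{enumerate}
\end{thm}

There is no arithmetic condition on $\theta$. Irrationality cannot simply be dropped, since no iterate of a transcendental entire function is the identity on a disk.

We give three applications. Let $q_n$ be the denominators of the continued fraction convergents of $\theta$. Brjuno proved that there is always a Siegel disk if $\sum q_n^{-1}\log q_{n+1}<\infty$, and Yoccoz \cite{Yo1} proved that this condition is necessary for quadratic polynomials. Douady conjectured that it is necessary for every rational map of degree at least two; see \cite{Do,Ge2}. It is also necessary in certain families of entire functions \cite{Ge1,Ok}. I know of no earlier example of a non-linear entire function with a Siegel disk that violates it.

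\begin{cor}\label{cor1}
Every irrational number is the rotation number of a Siegel disk of some transcendental entire function.
\end{cor}

A problem of Douady and Sullivan asks if every Siegel disk of a rational map is a Jordan domain. This is known in many cases, e.g., \cite{PZ,Zh}. Siegel disks of entire functions can be unbounded, so for them the question concerns bounded disks. Mart\'i-Pete, Rempe and Waterman ask in \cite[Section 1]{MRW} if every bounded invariant Fatou component of an entire function is bounded by a simple closed curve. The answer is no, and the boundary need not contain any arc.

\begin{cor}\label{cor2}
There is a transcendental entire function with a bounded Siegel disk whose boundary is a pseudo-circle.
\end{cor}

A Cremer point has small cycles if each of its neighborhoods contains some other periodic orbit. P\'erez-Marco \cite{PM1} proved that every Cremer point has small cycles unless
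\begin{equation}\label{PMsum}
\sum q_n^{-1}\log\log q_{n+1}=\infty,
\end{equation}
and that this is sharp for locally defined maps. Whether a rational map can have a Cremer point without small cycles is a well known question; see \cite[\S 11]{Mi}. For entire functions we get the exact answer.

\begin{cor}\label{cor3}
If $\theta$ satisfies \eqref{PMsum}, then some transcendental entire function has a Cremer point with rotation number $\theta$ and no small cycles.
\end{cor}

Besides the theorems of Bishop and Rempe-Gillen, the closest precedent for Theorem \ref{main} is the straightening theorem for polynomial-like maps \cite{DH}. Runge's theorem has been used to prescribe the dynamics of entire functions on wandering sets since \cite{EL}; recent results of this kind are in \cite{MRW,EMR}. Postsingularly finite topological models are realized in \cite{vS}. None of these methods applies to a local model. The set $K$ is not wandering, and an arbitrarily small perturbation of $g$ can destroy its dynamics. There is also no fundamental annulus in which to do surgery, because the invariant set in a small neighborhood of $K$ always reaches the boundary of that neighborhood \cite{PM2}.

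Here is the idea of the proof. We enlarge $K$ to an invariant continuum $L$. Suppose first that $L$ has a point outside a large disk $D'$. The dynamics just outside $L$ is that of a circle diffeomorphism, and this gives a collar around $L$ in which every orbit leaves $D'$ within a bounded time. We approximate the model by a polynomial, and keep the model itself inside the collar. Then we pull back the dilatation created in the collar, stopping soon after an orbit leaves $D'$. The result is holomorphic on $D'$ and is conjugate to the model on $L$.

So the real task is to make $L$ longer while hardly changing the map on a disk $D$ where it has already been built. We pull a small piece of $L$ out along an arc, and pull its preimages along the preimages of the arc. This leaves the map on $D$ unchanged. By recurrence the chain of preimages comes back to the outside of $D$, and there we are free to end it. Alternating the two steps gives an entire function in the limit.

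The collars are a weak form of P\'erez-Marco's quasi-invariant curves \cite{PM3}, and the estimate behind them is a crude form of Yoccoz's complex Denjoy lemma \cite{Yo2}; we include a proof. Lemma \ref{straighten} is a version of Shishikura's principle for quasiconformal surgery \cite{Sh}. Unlike Bishop's theorem, our construction gives no bound on the singular values of $f$. I do not know if $f$ can be taken in the Eremenko-Lyubich class, or of finite order.

\section{Reduction to a model that sticks out}

We write $D(z,r)$ for an open disk, and ``near $A$'' means on some neighborhood of $A$. For compact $A$, let $\Fill(A)$ be the complement of the unbounded component of $\C\setminus A$. A compact planar set homeomorphic to a full one is full. Every full compact set has arbitrarily small full compact neighborhoods, which can be taken to be closed Jordan domains if the set is connected.

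A quasiconformal map of the plane is \emph{normalized} if it fixes $0$ and $1$. Normalized maps tend to the identity locally uniformly as their quasiconstants tend to $1$. If $(f,L)$ is a local model, $f^{-1}$ always means the inverse of the restriction of $f$ to a small neighborhood of $L$.

\begin{thm}[P\'erez-Marco {\cite[Theorems 1 and 2]{PM2}}]\label{PM}
Let $g$ have an irrationally indifferent fixed point at $0$ with rotation number $\theta$.
\begin{enumerate}
\item Suppose $U$ is a closed Jordan domain with $0\in\Int U$, and $g$ and $g^{-1}$ are defined and one-to-one near $U$. Then there is a full continuum $K_1\subset U$ with $0\in K_1$, $g(K_1)=K_1$ and $K_1\cap\partial U\ne\emptyset$.
\item Suppose $(g,K)$ is a local model, $K\neq\{0\}$, and $\Psi_0$ maps $\{|\zeta|>1\}$ conformally onto $\C\setminus K$, fixing $\infty$. Then $\Psi_0^{-1}\circ g\circ\Psi_0$ extends analytically across the unit circle, and restricts there to a diffeomorphism with rotation number $\theta$.
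\end{enumerate}
\end{thm}

We also use Naishul's theorem (\cite{Na}, see also \cite{PM2}): the multiplier of an indifferent fixed point is invariant under orientation preserving topological conjugacy of germs.

A \emph{stage} is a quadruple $(f,K,L,D)$ where $(f,K)$ and $(f,L)$ are local models, $D$ is a closed Jordan domain, $f$ is holomorphic near $\Fill(D\cup L)$, and
$$K\subset L\cap\Int D,\qquad L\not\subset D.$$
We do not assume that $f$ is one-to-one on $D$.

Every local model $(g,K)$ is part of a stage. Choose a closed Jordan neighborhood $U$ of $K$ near which $g$ and $g^{-1}$ are one-to-one, and let $K_1$ be given by Theorem \ref{PM}. Then $L=\Fill(K\cup K_1)\subset U$ satisfies $g(L)=L$ and meets $\partial U$. For $D$ take any closed Jordan neighborhood of $K$ in $\Int U$. Thus it suffices to prove Theorem \ref{main} starting from a stage.

\section{The proof of Theorem \ref{main}}

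We deduce the theorem from two lemmas, which are proven in Sections \ref{stretch sec} and \ref{extend sec}. In both of them $h$ denotes a normalized quasiconformal map, with quasiconstant at most $1+\epsilon$, so that $h_{\bar z}=0$ almost everywhere on $K$.

\begin{lemma}[Stretching]\label{stretch}
Let $(f,K,L,D)$ be a stage, $z_*\notin\Fill(D\cup L)$, $R<\infty$ and $\epsilon>0$. There are such an $h$ and a stage $(\tilde f,h(K),\tilde L,h(D))$ so that
\begin{enumerate}
\item $\tilde f\circ h=h\circ f$ near $D$,
\item $\tilde L$ contains a point of modulus greater than $R$,
\item $h(z_*)\notin\Fill(h(D)\cup\tilde L)$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Extension]\label{extend}
Let $(f,K,L,D)$ be a stage. Let $D'\supset D$ be a closed disk with $L\not\subset D'$, and let $z_*\in\Int D'\setminus\Fill(D\cup L)$. Then $L$ has a neighborhood $V$ with the following property. For every $n$ and $\epsilon>0$ there are such an $h$ and a stage $(\tilde f,h(K),h(L),h(D'))$ so that $F=h^{-1}\circ\tilde f\circ h$ satisfies
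\begin{enumerate}
\item $F=f$ on $V$ and $|F-f|<\epsilon$ on $D$,
\item $\tilde f$ has at least $n$ critical points in $\Int h(D')$, counting multiplicity.
\end{enumerate}
\end{lemma}

We define stages $(f_n,K_n,L_n,D_n)$ and normalized maps $\varphi_n$ with $K_n=\varphi_n(K)$. Start with the stage of the previous section and let $\varphi_0$ be the identity. Given the $n$th stage, choose $z_*\notin\Fill(D_n\cup L_n)$ and $R>n+2$ so that $D(0,R-1)$ contains $D_n$ and $z_*$. Apply Lemma \ref{stretch}. Then apply Lemma \ref{extend} to the result, with $D'=\overline{D(0,R)}$ and the image of $z_*$. This gives the next stage. Let $h_n$ be the composition of the two quasiconformal maps, and let $\varphi_{n+1}=h_n\circ\varphi_n$. Then
\begin{equation}\label{conj}
f_n\circ\varphi_n=\varphi_n\circ g\quad\text{on }K
\end{equation}
for all $n$. The germs of $f_n$ and $f_{n+1}$ at $0$ are conjugate by $h_n$, so $f_n'(0)=g'(0)$ by Naishul's theorem.

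By taking $\epsilon$ small in both lemmas, we can make $D_{n+1}$ contain $D_n$ and $D(0,n+1)$. We can also make the quasiconstant of $h_n$ as near $1$ as we wish, and make $f_{n+1}-f_n$ as small as we wish on any given compact subset of $\Int D_n$. If these errors decrease quickly enough, then $f_n$ converges locally uniformly to an entire function $f$, and $\varphi_n$ converges to a map $\varphi$ with quasiconstant at most $1+\epsilon$. The conjugacy and (2) follow by taking limits. The derivatives of $\varphi_n$ converge weakly in $L^2_{\rm loc}$, which gives (1). If the errors after step $n$ are small enough, Rouch\'e's theorem shows that $f$ has at least $n$ critical points. Since $f$ is not constant, it is transcendental.

It remains to arrange (3). For a map $F$ and a compact set $W$, let
$$W[F,k]=\{z: F^j(z)\in W\text{ for }0\le j\le k\}.$$
By compactness, an open set that contains $W[F,\infty]$ contains $W[F,k]$ for some finite $k$. It then also contains $W[F_1,k]$ for every continuous $F_1$ close enough to $F$ on $W$.

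Suppose $W\subset\Int D_0$ is a compact neighborhood of $0$ with $W[g,\infty]\subset K$, and let $W_n=\varphi_n(W)\subset\Int D_n$. We claim that we can keep
\begin{equation}\label{trap}
W_n[f_n,\infty]\subset K_n
\end{equation}
for all $n$. Lemma \ref{stretch} preserves this property because it gives an exact conjugacy on $D$. In Lemma \ref{extend}, the remark above shows that for small $\epsilon$ every $F$-orbit staying in the current copy of $W$ lies in $V$. Such an orbit is an $f$-orbit, so the property is again preserved.

Now fix a compact neighborhood $W'\subset\Int W$ of $0$. By \eqref{trap} there is a $k_n$ so that $W_n[f_n,k_n]$ is within $1/n$ of $K_n$. If the errors from step $n$ on are small enough, then $\varphi(W')[f,k_n]\subset W_n[f_n,k_n]$. Letting $n\to\infty$ gives $\varphi(W')[f,\infty]\subset\varphi(K)$, which is (3). The theorem now rests on the two lemmas.

\section{Straightening a partially defined map}

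We regard a complex dilatation $\nu$ as a measurable conformal structure, and write $F^*\nu$ for its pullback. If $F$ is defined on an open set $O$, we consider an orbit to end as soon as it leaves $O$.

\begin{lemma}\label{straighten}
Let $F:O\to\C$ be quasiregular and nowhere locally constant, and let $\nu$ be a conformal structure on $\C$, both with quasiconstant at most $\kappa$. Let $S\subset O$ be a Borel set so that $F^*\nu=\nu$ almost everywhere on $O\setminus S$. Suppose no orbit meets $S$ more than $m$ times. Then there is a normalized $h$, with quasiconstant at most $\kappa^{3m+1}$, so that $h\circ F\circ h^{-1}$ is holomorphic on $h(O)$. The dilatation of $h$ equals $\nu$ at almost every point whose orbit misses $S$.
\end{lemma}

\begin{proof}
Let $n(z)=0$ if the orbit of $z$ misses $S$. Otherwise let $n(z)-1$ be the time of its last visit to $S$. Define $\mu(z)=((F^{n(z)})^*\nu)(z)$. Then $F^*\mu=\mu$ almost everywhere on $O$.

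Measure the distance between two structures at a point by the logarithm of their relative quasiconstant. Pullback is an isometry for this distance. Hence the distance at $z$ between $(F^{k+1})^*\nu$ and $(F^k)^*\nu$ is zero if $F^k(z)\notin S$, and is at most $3\log\kappa$ otherwise. So $\mu$ has quasiconstant at most $\kappa^{3m+1}$. Let $h$ be the normalized map with dilatation $\mu$.
\end{proof}

\section{Collars and returns}

Let $(f,L)$ be a local model with $L\ne\{0\}$. With $\Psi_0$ as in Theorem \ref{PM} for $L$, put $\Psi(z)=\Psi_0(e^{-2\pi iz})$ for $z=t+iy$, $y>0$. There is an increasing analytic diffeomorphism $G$ of $\R$, commuting with $t\mapsto t+1$ and with irrational rotation number, whose extension to a strip satisfies $f\circ\Psi=\Psi\circ G$.

Suppose $\gamma$ is an arc in $\C\setminus L$ that ends at $x\in L$, and $N$ is an open disk centered at $x$. Let $N^*$ be the component of $N\setminus L$ containing the final part of $\gamma$. The arc lifts under $\Psi$ to an arc ending at some $t_0\in\R$, and by Lindel\"of's theorem $\Psi$ has non-tangential limit $x$ at $t_0$. By Wolff's lemma there are arbitrarily small semicircles around $t_0$ with arbitrarily short images. (For these facts see \cite[Chapters 2 and 4]{Po}.) The semicircles meet both the lifted arc and the vertical line through $t_0$. Hence, for every $a$,
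\begin{equation}\label{cone}
\Psi(\{|t-t_0|\le ay,\ 0<y\le y_0\})\subset N^*\quad\text{if $y_0$ is small enough.}
\end{equation}

Let $p/q$ and $p'/q'$ be consecutive convergents of the rotation number of $G$. Let $I(t)$ be the interval between $t$ and $G^q(t)-p$, and let $\ell(t)$ be its length. We need the following parts of Denjoy's theory \cite[Chapter I]{MS}, where the constants depend only on $G$. The intervals $I(G^j(t))$, $0\le j<2q'$, cover $\R/\Z$, and overlap at most twice apart from endpoints. Consequently
\begin{equation}\label{denjoy}
\sum_{0\le j<2q'}\ell(G^j(t))\le2,\qquad (G^j)'(t)\simeq\frac{\ell(G^j(t))}{\ell(t)}\quad(0\le j<2q').
\end{equation}
Also $(G^q)'\simeq1$, so $|\ell'|=O(1)$, and $\max\ell\to0$ as $q\to\infty$.

\begin{lemma}[Collars]\label{collar}
Let $N^*$ be as above, and let $V''$ be a neighborhood of $L$. There are open sets $V,V'$ with $L\subset V\subset\overline V\subset V'\subset V''$, a compact set $Q\subset N^*$, and an integer $m$ so that
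\begin{enumerate}
\item $f(V)\cup f^{-1}(V)\subset V'$,
\item for each $z\in V'\setminus V$ there is a $j\le m$ with $f^j(z)\in Q$ and $z,f(z),\dots,f^j(z)\in V''$.
\end{enumerate}
In particular, an orbit that starts in $V$ stays in $V''$ until it meets $Q$, or forever if it never does.
\end{lemma}

\begin{proof}
We take
$$V=L\cup\Psi(\{0<y<\eta_1\ell(t)\}),\qquad V'=L\cup\Psi(\{0<y<\eta_0\ell(t)\}),$$
where $0<\eta_1<\eta_0$ depend only on $G$, and $q$ is large.

Let $z=t+iy$ with $0<y\le\eta_0\ell(t)$, and put $d_j=G^j(z)-G^j(t)$. We claim that if $\eta_0$ is small, then
\begin{equation}\label{dj}
\left|\frac{d_j}{iy\,(G^j)'(t)}-1\right|\le\frac12,\qquad 0\le j<2q'.
\end{equation}
Indeed, $d_{j+1}=G'(G^j(t))\,d_j\,(1+O(|d_j|))$. If \eqref{dj} holds up to $j$, then $|d_0|+\dots+|d_j|=O(\eta_0)$ by \eqref{denjoy}. The product of the error factors is therefore $1+O(\eta_0)$, and \eqref{dj} holds for $j+1$.

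Next, $G^{\pm1}(z)=G^{\pm1}(t)+O(y)$, $\ell(G^{\pm1}(t))\simeq\ell(t)$ and $|\ell'|=O(1)$. So (1) holds if $\eta_1$ is small enough, independently of $q$.

Now suppose $\eta_1\ell(t)\le y\le\eta_0\ell(t)$. By \eqref{denjoy} and \eqref{dj}, both $|d_j|$ and $\im G^j(z)$ are comparable to $\ell(G^j(t))$ for $j<2q'$, with constants independent of $q$. Choose $j<2q'$ with $t_0\in I(G^j(t))$ modulo $1$. Then, modulo $1$, the point $G^j(z)$ lies in the set
$$\{|t-t_0|\le ay,\quad c\min\ell\le y\le C\max\ell\},$$
where $a,c,C>0$ do not depend on $q$. Let $Q$ be the image of this compact set under $\Psi$, and let $m=2q'$. For large $q$, \eqref{cone} gives $Q\subset N^*$, and the points $\Psi(G^i(z))$, $i\le j$, lie in $V''$.
\end{proof}

If $D$ is a closed Jordan domain with $L\not\subset D$, then the boundary of $Z=\C\setminus\Fill(D\cup L)$ is not contained in $D$. Join a point of $Z$ close to $\partial Z\setminus D$ to a nearest point of $L$. This gives a segment $\gamma\subset Z$ ending at a point of $L\setminus D$. If $\overline N$ misses $D$, then $N^*\subset Z$. We will use such segments below.

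\begin{lemma}[Returns]\label{return}
Let $(f,K,L,D)$ be a stage and $Z=\C\setminus\Fill(D\cup L)$. There are $J\ge1$, a point $x_0\in L$, and an open disk $B_0$ with $x_0\in\partial B_0$, with the following properties. If $x_j=f^{-j}(x_0)$ and $B_J=f^{-J}(B_0)$, then
\begin{enumerate}
\item $f^j(x_0)\ne x_0$ for $1\le j\le J$,
\item $x_0,x_J\notin D$,
\item $\overline{B_0}\setminus\{x_0\}$ and $\overline{B_J}\setminus\{x_J\}$ lie in $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal E\subset\R/\Z$ be the set of $t$ for which $\Psi(t+iy)$ lies in $Z$ for all small $y$ and tends to a point of $L\setminus D$ as $y\to0$. We first show that $\mathcal E$ has positive measure. Take $\gamma$, $N$ and $t_0$ as above, and consider the box $[t_0-y,t_0+y]\times(0,y]$. As $y\to0$, the image of its top side lies in $N^*$ and tends to $x$, and the area of the image of the box tends to zero. By Cauchy-Schwarz, the average length of the images of its vertical segments also tends to zero. So for small $y$, at least half of these segments end in $\mathcal E$.

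Since $(G^q)'\simeq1$, infinitely many of the sets $G^n(\mathcal E)$ have measure bounded below. Two of them overlap in positive measure. Hence $\mathcal E\cap G^J(\mathcal E)$ has positive measure for some $J\ge1$. Only finitely many points of $L$ have period at most $J$, because no iterate of $f$ is the identity near $L$. By the theorem of F. and M. Riesz, we can choose $t\in\mathcal E\cap G^J(\mathcal E)$ so that the limit of $\Psi(t+iy)$ is none of these points.

The curve $G^{-J}(t+iy)$ approaches $G^{-J}(t)\in\mathcal E$ non-tangentially. So for small $y$, both $\zeta=\Psi(t+iy)$ and $f^{-J}(\zeta)$ lie in $Z$, and both converge to points of $L\setminus D$ as $y\to0$. Let $B$ be the largest open disk centered at $\zeta$ that misses $L$, and let $x_0\in L\cap\partial B$. For small $y$, (1) and (2) hold, and $B$ and $f^{-J}(B)$ miss $D\cup L$. These two sets are connected and meet $Z$, so they lie in $Z$. Let $B_0\subset B$ be a smaller disk tangent to $\partial B$ at $x_0$.
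\end{proof}

\section{Extending the domain}\label{extend sec}

Now we prove Lemma \ref{extend}. Let $Z'=\C\setminus\Fill(D'\cup L)$. Choose $\gamma$ and $N$ as in the last section, using $D'$ in place of $D$, so that $N^*\subset Z'$. Let $X$ be a full compact neighborhood of $\Fill(D\cup L)$ that omits $z_*$ and near which $f$ is holomorphic. Let $V''$ be a neighborhood of $L$ whose closure lies in $\Int X$ and contains no critical point of $f$. Take $V,V',Q,m$ from Lemma \ref{collar}. Let $Q'\subset Z'$ be a compact neighborhood of $Q$, and put $O=\C\setminus Q'$.

Fix a smooth function $\chi$ with compact support in $V'$ that equals $1$ near $\overline V$. The support $S$ of $\nabla\chi$ is a compact subset of $V'\setminus V$. By Runge's theorem, there are polynomials $P$ that converge to $f$ uniformly on $X$, and to $(z-z_*)^{n+1}$ on a small closed disk around $z_*$ in $\Int D'\setminus X$. Put
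$$F=P+\chi\,(f-P).$$
Then $F=f$ on $V$, and $F$ is holomorphic off $S$. As $P\to f$, we have $F\to f$ uniformly on $X$ and in $C^1$ near $S$. So the quasiconstant of $F$ tends to $1$.

When $P$ is close enough to $f$, Lemma \ref{collar} and uniform continuity show that the $F$-orbit of each point of $S$ enters $Q'$ within $m$ steps. Thus no orbit of $F|_O$ meets $S$ more than $m+1$ times, and $m$ does not depend on $P$. Apply Lemma \ref{straighten} with $\nu=0$. We get a map $h$, with quasiconstant as near $1$ as we wish, so that $\tilde f=h\circ F\circ h^{-1}$ is holomorphic on $h(O)$. This set contains $\Fill(h(D')\cup h(L))$.

Orbits in $K$ miss $S$, so $h_{\bar z}=0$ almost everywhere on $K$. Since $h$ conjugates $f$ to $\tilde f$ near $L$, Naishul's theorem shows that $(\tilde f,h(K),h(L),h(D'))$ is a stage. Finally, $P$ has $n$ critical points close to $z_*$, and $h$ sends them to critical points of $\tilde f$ with the same multiplicities. \qed

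\section{Stretching the continuum}\label{stretch sec}

Now we prove Lemma \ref{stretch}. Let $E=\Fill(D\cup L)$ and $Z=\C\setminus E$. Take $J$, $x_j$, $B_0$ and $B_J$ from Lemma \ref{return}. The points $x_0,\dots,x_J$ are distinct. None of them is in $K$, since $K$ is invariant and $x_0\notin D$.

\subsection*{Step 1: a chain of arcs}
Let $X_1$ be a full compact neighborhood of $E$ that omits $z_*$ and near which $f$ is holomorphic. Choose a smooth arc $s_0$ that starts at $x_0$ along a radius of $B_0$, otherwise lies in $Z$, and ends at a point of modulus greater than $R+1$. We require $s_0\setminus\{x_0\}$ to avoid $z_*$ and the finitely many points $f^j(c)$, $1\le j\le J$, where $c$ is a critical point with $c,\dots,f^{j-1}(c)\in X_1$.

Let $A$ be the union of $s_0$, $\overline{B_0}$, $\overline{B_J}$ and two arcs in $Z$ joining $B_0$ and $B_J$ to infinity. For a compact set $C$ with $C\cap A=\{x_0,x_J\}$, define
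$$A(C)=\bigcup_{z\in A\setminus C}D\bigl(z,\tfrac12\dist(z,C)\bigr).$$
All components of this open set are unbounded, and its closure meets $C$ only at $x_0$ and $x_J$. So $X=X_1\setminus A(E)$ is a full compact set containing $E$, and
$$E\setminus\{x_0,x_J\}\subset\Int X,\qquad X\cap A=\{x_0,x_J\}.$$

For $j=1,\dots,J-1$, lift $s_{j-1}$ under $f$, starting at $x_j\in\Int X$. Continue until the lift is complete or first meets $\partial X$, and call the resulting arc $s_j$. Our choice of $s_0$ ensures that no critical point is met. Since $f(L)=L$, we have $s_j\cap L=\{x_j\}$.

The arcs $s_0,\dots,s_{J-1}$ are disjoint. Indeed, if $s_i$ meets $s_j$ with $i<j$, then $s_0$ meets $s_{j-i}\subset X$. The common point must be $x_0$, which forces $x_0=x_{j-i}$.

Let $Y_0=\Fill(E\cup s_1\cup\dots\cup s_{J-1})\subset X$. If the lift $s_j$ was stopped early, its endpoint lies in $\partial X\setminus E$. In that case choose a small open disk $\Delta_j$ around the endpoint, disjoint from $E$ and the other arcs, so that $s_j$ enters it exactly once. The set $\Delta_j\setminus s_j$ is connected and meets $\C\setminus X$. Hence
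\begin{equation}\label{finger}
Y_0\cap\Delta_j=s_j\cap\Delta_j.
\end{equation}
If the lift was complete, put $\Delta_j=\emptyset$.

\subsection*{Step 2: charts}
Let $I=[-1,0]$. A \emph{chart} will mean a smooth embedding $\Phi$ of a neighborhood of $I$ so that $\Phi_{\bar z}=0$ on $I$. Its quasiconstant on a thin neighborhood of $I$ is close to $1$. Any smooth regular parametrization $\sigma:I\to\C$ of an arc gives the chart $\sigma(x)+iy\sigma'(x)$. Patching such a chart to a M\"obius map, we get a chart $\Phi_0$ with $\Phi_0(I)=s_0$ and $\Phi_0(0)=x_0$, which agrees near $0$ with a M\"obius map of the left half-plane onto $B_0$.

Given $\Phi_{j-1}$, with $1\le j<J$, lift it under $f$ along $s_j$. The lift is defined near an interval $[a,0]\subset I$. If $a=-1$, call it $\Phi_j$. Otherwise choose a smooth increasing diffeomorphism $\tau:I\to[a,0]$ that is the identity except over the part of $s_j$ well inside $\Delta_j$. Let $\Phi_j$ be the lift precomposed with $x+iy\mapsto\tau(x)+iy\tau'(x)$. In either case $\Phi_j$ is a chart with $\Phi_j(I)=s_j$ and $\Phi_j(0)=x_j$, and
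\begin{equation}\label{match}
\Phi_{j-1}\circ\Phi_j^{-1}=f\quad\text{near $s_j$, except on a compact subset of $\Delta_j$.}
\end{equation}
Finally, define $\Phi_J=f^{-1}\circ\Phi_{J-1}$ near $0$.

Fix a small $\delta>0$ so that the following hold on a neighborhood of $\overline{D(0,\delta)}$. All the $\Phi_j$ are conformal, and $f\circ\Phi_j=\Phi_{j-1}$. Their images lie in a neighborhood $\Omega$ of $L$ on which $f$ is one-to-one. The maps $\Phi_0$ and $\Phi_J$ send points with $\re z<0$ into $B_0$ and $B_J$. The image of $\Phi_J$ misses $D$ and $s_0,\dots,s_{J-1}$.

\subsection*{Step 3: a collar and channels}
Choose a neighborhood $V''$ of $L$, with compact closure in $\Omega$, so that
$$f(\overline{V''})\cap s_j\subset\Phi_j(D(0,\delta)),\qquad 0\le j<J.$$
Apply Lemma \ref{collar} with $\gamma=\Phi_J([-\delta,0))$ and a disk $N$ around $x_J$ that misses $D$ and all the arcs $s_j$. This gives sets $V$ and $Q$. The connected set $N^*$ misses $D$, $L$ and the arcs, and it meets $B_J\subset\C\setminus X$. So $Q$ misses $Y_0\cup s_0$.

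Let $U$ be the open $r$-neighborhood of $I$, where $r<\min(\delta/2,1/4)$. Define \emph{channels} $U_j=\Phi_j(U)$ for $0\le j<J$, and let $U_J=\Phi_J(U\cap D(0,\delta))$. Write $\mathcal U=U_0\cup\dots\cup U_{J-1}$. For all small $r$:
\begin{enumerate}
\item[(a)] the sets $\overline{U_0},\dots,\overline{U_J}$ are disjoint and miss $K$; also $\overline{U_0}$ and $\overline{U_J}$ miss $D$, and $\overline{U_0}$ misses $Q$ and $z_*$;
\item[(b)] $L\cap\overline{U_j}$ corresponds under $\Phi_j$ to points with $\re z\ge0$, and so does $X\cap\overline{U_j}$ for $j=0,J$;
\item[(c)] $f(V'')\cap U_j\subset\Phi_j(D(0,\delta))$ for $j<J$;
\item[(d)] $\Phi_j(D(0,2r))$ misses $Q$ for every $j$, and $f(\Phi_0(D(0,2r)))\subset V\setminus\mathcal U$.
\end{enumerate}
For the last part of (d), note that $f(x_0)\in L\setminus\{x_0,\dots,x_{J-1}\}$ by Lemma \ref{return}(1).

Define $f_1=\Phi_{j-1}\circ\Phi_j^{-1}$ on $U_j$ for $1\le j<J$, and $f_1=f$ elsewhere. By \eqref{finger} and \eqref{match}, for small $r$ the map $f_1$ is smooth near $Y_0$ and equals $f$ near $E$.

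Let $Y=Y_1\setminus A(Y_0)$, where $Y_1$ is a small full compact neighborhood of $Y_0$. Then $Y$ is full, it contains $Y_0$, and $Y_0\setminus\{x_0,x_J\}\subset\Int Y$. If $Y_1$ is small enough, then $f_1$ is smooth near $Y$, the set $Y$ misses $Q$ and $z_*$, and (b) holds with $Y$ in place of $X$.

\subsection*{Step 4: the stretch}
Fix a smooth $\chi:\C\to[0,1]$ that equals $1$ near $0$ and has compact support in $D(0,r)$. For small $w>0$ let $b=e^{-1/w}$, and define
$$\psi(z)=z+w\,\chi(z)\log(z+b)\quad\text{on}\quad\Sigma=\{z\in U:\re z>-b/2\}.$$
Then $\Sigma\subset D(0,2r)$ and $\psi(0)=-1$. The logarithm is bounded on the support of $\nabla\chi$, so with $r$ fixed,
$$\psi_z=1+\frac{w\chi}{z+b}+O(w),\qquad\psi_{\bar z}=O(w).$$
Here $\re(1/(z+b))>0$ and $\Sigma$ is convex. Integrating along a segment gives
$$\re\frac{\psi(z_1)-\psi(z_2)}{z_1-z_2}\ge1-O(w).$$
So $\psi$ is one-to-one, with quasiconstant $1+O(w)$.

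On $\Sigma$ we have $b/2\le|z+b|\le1$ and $|\arg(z+b)|\le\pi/2$. Hence $\psi(z)$ is within $|z|+O(w)$ of $I$. Also $\psi(z)-z\to0$ uniformly outside any neighborhood of $0$. Therefore
\begin{equation}\label{thin}
\dist(\psi(z),I\cup\{z\})\to0\quad\text{uniformly on $\Sigma$ as }w\to0.
\end{equation}
Since $\psi$ is the identity off the support of $\chi$, it follows that $\psi(\Sigma)\subset U$ for small $w$.

Put $T_j=\Phi_j(\psi(\Sigma))\subset U_j$ for $j<J$, and $T_J=\Phi_J(\Sigma)$. Define
$$H=\begin{cases}\Phi_j\circ\psi\circ\Phi_j^{-1}&\text{on }\Phi_j(\Sigma),\ 0\le j<J,\\ \text{the identity}&\text{on }\C\setminus\mathcal U.\end{cases}$$
We leave $H$ undefined on the rest of $\mathcal U$. It is one-to-one. By (a) and (b), it is a smooth embedding near $L$ and is the identity near $K$. It sends $x_0$ to the far end of $s_0$.

\subsection*{Step 5: the new map}
Let $O_0$ be a small connected open neighborhood of $Y$. We may assume that $f_1$ is smooth on $O_0$, that $O_0$ misses $Q$, and that $O_0\cap U_j\subset\Phi_j(\Sigma)$ for $j=0,J$. The map that equals $H$ on $U_0$ and the identity elsewhere is an embedding of $O_0$. Let $O$ and $Y^*$ be the images of $O_0$ and $Y$. Then $O$ is open and misses $Q$, and $Y^*\subset O$ is compact, full and omits $z_*$. Moreover,
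$$O\cap U_0\subset T_0,\qquad O\cap U_J\subset T_J.$$
For $1\le j<J$, the compact set $s_j\cup(L\cap\overline{U_j})$ lies in $\Int Y$. So \eqref{thin} shows that for small $w$,
\begin{equation}\label{fill}
\Fill(D\cup H(L))\subset Y^*.
\end{equation}

Define $F$ on $O$ by
$$F=\begin{cases}f\circ H^{-1}&\text{on }O\cap U_0,\\ H\circ f&\text{on }O\cap U_J,\\ f_1&\text{elsewhere.}\end{cases}$$
The pieces fit together smoothly because $\psi$ is the identity off the support of $\chi$. We have $F=f$ near $D$. The quasiconstants of $F$ and $H$ are as near $1$ as we wish if first $r$ and then $w$ is small.

Let
$$S=\{z\in O: z\in\mathcal U\text{ or }F(z)\in\mathcal U\}\setminus(T_0\cup\dots\cup T_J).$$
We claim the following.
\begin{itemize}
\item[$(*)$] Suppose $u\in V''$, $H(u)$ is defined, and $H(u)\in O$. Then $H(f(u))$ is defined, $F(H(u))=H(f(u))$, and $H(u)\notin S$.
\end{itemize}
If $u\in\Phi_j(\Sigma)$ for some $0\le j\le J$, then $H(u)\in T_j$. The identity then follows from the definitions, using (d) when $j=0$. Otherwise $H(u)=u$ lies in none of $U_0,\dots,U_J$, so $F(u)=f(u)$. It is enough to show that $f(u)\notin\mathcal U$. If $f(u)\in U_j$ with $j<J$, then by (c) we have $f(u)=\Phi_j(z)$ for some $z\in U\cap D(0,\delta)$. Since $f$ is one-to-one on $\Omega$, this gives $u=\Phi_{j+1}(z)\in U_{j+1}$, a contradiction. This proves $(*)$. In particular, $F\circ H=H\circ f$ near $L$.

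\subsection*{Step 6: straightening}
Let $\nu$ be the complex dilatation of $H^{-1}$ on $T_0\cup\dots\cup T_{J-1}$, and let $\nu=0$ elsewhere. On each $O\cap T_j$, $0\le j\le J$, we have $H^{-1}\circ F=f\circ H^{-1}$, so $F^*\nu=\nu$ there. At the remaining points $z\in O\setminus S$ we have $F(z)=f(z)$, and $\nu$ vanishes at both $z$ and $F(z)$. Thus $F^*\nu=\nu$ almost everywhere on $O\setminus S$.

We show that an orbit of $F$ meets $S$ at most $J+1$ times. At its first visit to $S$, or one step later, the orbit is in $\mathcal U$. Since $F$ maps $O\cap U_j$ into $U_{j-1}$ for $1\le j<J$, the orbit either ends or reaches $O\cap U_0\subset T_0$ within $J$ steps of that visit. In the second case, (d) shows that its next point is some $u\in V\setminus\mathcal U$, so that $u=H(u)$.

By Lemma \ref{collar}, the points $u_k=f^k(u)$ stay in $V''$ until one of them is in $Q$. By $(*)$ and induction, the rest of the $F$-orbit consists of the points $H(u_k)$ and misses $S$, up to that time or until it ends. If $u_k\in Q$, then $H(u_k)=u_k$ by (d). This point is not in $O$, so the orbit ends there. Hence there are no further visits to $S$.

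The bound $J+1$ does not depend on $r$ or $w$. So Lemma \ref{straighten} gives a normalized $h$, with quasiconstant as near $1$ as we wish, so that $\tilde f=h\circ F\circ h^{-1}$ is holomorphic on $h(O)$. Orbits in $K$ miss $\mathcal U$, so $h_{\bar z}=0$ almost everywhere on $K$.

Let $\tilde L=h(H(L))$. The map $h\circ H$ conjugates $f$ near $L$ to $\tilde f$ near $\tilde L$, and equals $h$ near $K$. By Naishul's theorem, $(\tilde f,\tilde L)$ and $(\tilde f,h(K))$ are local models. By \eqref{fill}, $\tilde f$ is holomorphic near $\Fill(h(D)\cup\tilde L)$, and this set omits $h(z_*)$. Finally, $H(x_0)\notin D$ and $|H(x_0)|>R+1$. So $\tilde L\not\subset h(D)$, and $\tilde L$ has a point of modulus greater than $R$ when $h$ is close to the identity. This proves Lemma \ref{stretch}, and with it Theorem \ref{main}. \qed

\section{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor1}]
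Apply Theorem \ref{main} to $g(z)=e^{2\pi i\theta}z$ and the closed unit disk. On the open disk, $\varphi$ is a conformal conjugacy from $g$ to $f$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Ch\'eritat \cite{Ch} constructed a one-to-one holomorphic map $g$ on a simply connected domain, with a Siegel disk $\Delta$ around $0$ that is compactly contained in the domain and whose boundary is a pseudo-circle. Apply Theorem \ref{main} with $K=\Fill(\overline\Delta)$. Then $f$ is conformally conjugate to an irrational rotation on the bounded domain $\varphi(\Delta)$. So $\varphi(\Delta)$ is an invariant simply connected subdomain of a Siegel disk of $f$. If it were a proper subdomain, its boundary would be an analytic curve. But its boundary is the pseudo-circle $\varphi(\partial\Delta)$, so it is the whole Siegel disk.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor3}]
Suppose \eqref{PMsum} holds. P\'erez-Marco (\cite{PM1}, see also \cite[\S11]{Mi}) constructed a map $g$ with rotation number $\theta$ and a neighborhood $\Omega$ of $0$ so that every forward orbit staying in $\Omega$ accumulates at $0$. We may assume that $g$ is one-to-one on $\Omega$. By Theorem \ref{PM} there is a local model $(g,K)$ with $\{0\}\ne K\subset\Omega$.

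Let $x$ be a point of $K$ of largest modulus, and let $\gamma$ be a radial segment ending at $x$ from outside. Choose a closed disk $W\subset\Omega$ around $0$ and a disk $N$ around $x$ that are disjoint. We check that every orbit staying in $W$ lies in $K$. Suppose instead that such an orbit starts at $z\notin K$. Apply Lemma \ref{collar} to $(g,K)$, with a neighborhood $V''\subset\Omega$ of $K$ that omits $z$. The orbit accumulates at $0$, so it enters $V$. By part (1) of the lemma, the point just before its first entry lies in $V'\setminus V$. By part (2), the orbit then meets $N$, which is impossible.

Now Theorem \ref{main} gives a transcendental entire $f$ with $f'(0)=e^{2\pi i\theta}$ for which every orbit staying close enough to $0$ lies in $\varphi(K)$. Such an orbit is the image of a $g$-orbit in $\Omega$, so it accumulates at $0$. This rules out both a Siegel disk and any other periodic orbit near $0$.
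\end{proof}

\end{document}
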